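\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{introremark}{Remark}[maintheorem]
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\PrePer}{\mathrm{PrePer}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Cl}{\operatorname{Cl}}

\title[Polynomial bounds for unicritical polynomials]
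{Polynomial bounds for preperiodic points of unicritical polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $d\ge4$ the polynomial $z^d+c$ has at most
$(d^{[K:\Q]}|\Delta_K|)^{C_0}$ preperiodic points in a number field
$K\ni c$, where $C_0$ is absolute and effective. The previous
unconditional uniform bounds, due to Zhang, are ineffective for
preperiodic points and doubly exponential in $d^4$ for periodic points.
Over $\Q$ we obtain $O_\epsilon(d^{1+\epsilon})$ periodic points for every
$d\ge4$, and the optimal bound of two for infinitely many even $d$,
including $4$, $6$ and $8$. In particular, $z^4+c$ has no rational cycle
of length greater than two and at most four rational preperiodic points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two theorems govern rational torsion on elliptic curves. Merel \cite{Mer}
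bounded it uniformly over number fields of given degree, and Mazur
\cite{Maz} had earlier found the best possible bound over $\Q$.
Morton--Silverman \cite{MS} conjectured the analogue of Merel's theorem
for preperiodic points of endomorphisms of projective space. For the
family $f_{d,c}(z):=z^d+c$ over a fixed number field, Zhang \cite{Zha}
recently proved that a uniform bound exists when $d\ge4$, and when $d=3$
and the field does not contain $\sqrt{-3}$. This paper concerns the size
of that bound.

\subsection*{Polynomial uniform boundedness}

Let $K$ be a number field with discriminant $\Delta_K$. We write
$\Per_K(f)$ and $\PrePer_K(f)$ for the sets of periodic and preperiodic
points of $f$ in $K$. The point at infinity is never counted.

\begin{maintheorem}\label{thm:main}
Let $K$ be a number field, let $d\ge4$, and let $c\in K$.
\begin{enumerate}[(a)]
\item For an absolute, effectively computable constant $C_0$,
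\[
\#\PrePer_K(f_{d,c})\le\bigl(d^{[K:\Q]}\,|\Delta_K|\bigr)^{C_0}.
\]
\item If $K$ has $s$ archimedean places, then for every $\epsilon>0$,
\[
\#\Per_K(f_{d,c})\cdot\#\PrePer_K(f_{d,c})
\ll_{K,\epsilon}d^{\,s+1+\epsilon},
\]
with an effective implied constant. In particular,
$\#\Per_K(f_{d,c})\ll_{K,\epsilon}d^{1+\epsilon}$ when $K$ is $\Q$ or an
imaginary quadratic field.
\end{enumerate}
\end{maintheorem}

\begin{introremark}
For $d\ge5$, the explicit bound on periodic points in
\cite[Appendix~1]{Zha} comes from the quantitative Mordell theorem of
Yu--Yuan--Zhou \cite{YYZ}. Both its logarithm and its exponent of the
discriminant exceed $2^{8g^2}$, where $g=(d-2)(d-3)/2$. The bound on
preperiodic points in \cite{Zha} is deduced through Doyle--Poonen
\cite[Theorem~1.8]{DP} and is not effective.
\end{introremark}

Apart from \cite{Zha}, the closest earlier results are the following.
\begin{itemize}
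\item Benedetto \cite{Ben07} bounds the number of preperiodic points of
any polynomial in terms of its number of places of bad reduction.
\item Rajagopal--Zhang \cite{RZ} prove
$\#\Per_K(f_{d,c})\le d^{[K:\Q]}$ when $c$ is integral at a place dividing
$d$. Theorem~\ref{thm:main}(b) gives a bound of comparable strength for
all $c$.
\item Under the $abc$ conjecture, Looper \cite{Loo} proves uniform
boundedness for $d\ge5$, and Panraksa \cite{Pan} and Doyle--Hindes
\cite{DH} obtain bounds independent of $d$.
\end{itemize}

\subsection*{The rational field}

For odd $d$ the map $f_{d,c}$ is increasing on $\R$, so over $\Q$ only
even degrees are of interest. Hutz \cite{Hut} conjectured that for even
$d\ge4$ there is no rational cycle of length greater than two. We prove
this for infinitely many $d$. Let $\omega(d)$ be the number of distinct
prime factors of $d$.

\begin{maintheorem}\label{thm:Q}
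Let $d\ge4$ be even and let $c\in\Q$.
\begin{enumerate}[(a)]
\item If $d$ has no prime factor greater than $3$, then
$\#\Per_\Q(f_{d,c})\le2$.
\item If $d=4$, then $\#\PrePer_\Q(f_{d,c})\le4$.
\item Suppose that $8\mid d$, that no prime factor of $d$ is $1$ modulo
$8$, and that $c\ne0,-1$. Then $\PrePer_\Q(f_{d,c})$ is empty or equals
$\{\pm P\}$ for a fixed point $P$.
\item If $d\not\equiv2\pmod{12}$, then
$\#\Per_\Q(f_{d,c})\le2^{2\omega(d)-1}=d^{o(1)}$.
\end{enumerate}
\end{maintheorem}

\begin{introremark}
For $c=0$ and $c=-1$ the rational preperiodic points are $0,\pm1$, and two
of them are periodic, so (a) is optimal. So is (b), since Panraksa's
example $z^4-19561/10^4$ from \cite{Pan} has the preperiodic points
$\pm13/10$ and $\pm9/10$. For $d=6$ and $d=8$, the bound $2$ replaces the
bounds $10^{2\cdot10^{90}}$ and $10^{2\cdot10^{547}}$ of \cite{Zha}.
\end{introremark}

We prove nothing new for $d=2,3$, and the bounds of
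Theorem~\ref{thm:main} still depend on $d$ and on $\Delta_K$.
Section~\ref{sec:open} discusses these limitations.

\subsection*{Proof strategy and organization}

Our starting point is Zhang's observation that, for distinct periodic
points $T$ and $P$, the valuations of $T-\zeta P$ away from $d$ are
constant modulo $d-1$ as $\zeta$ runs over $\mu_d\setminus\{1\}$. We fix a
prime $\ell\mid d-1$ and replace his twisted Fermat curves over $K(\mu_d)$
by the curves
\[
aY^\ell=1+X+\dots+X^{d-1}
\]
over $K$ itself. A pair $(T,P)$ gives a rational point with $X=T/P$ on one
of them.

Section~\ref{sec:heights} shows that these points are distinct and have
nearly the same height. Section~\ref{sec:kummer} allows $T$ to be strictly
preperiodic, and uses return times at the places dividing $d$ to show that
few twists $a$ are needed. Section~\ref{sec:gap} proves a form of
Mumford's gap principle \cite{Mum} with error $O(d)$. It shows that, for
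large $d$, our points are almost orthogonal in the Mordell--Weil lattice.
Section~\ref{sec:proof} bounds the rank of that lattice by descent and
proves Theorem~\ref{thm:main}. Comparing points of nearly equal height
with the rank is in the spirit of the Dem'janenko--Manin method, and
requires neither Faltings's theorem nor Vojta's inequality.

Section~\ref{sec:Q} proves Theorem~\ref{thm:Q} by choosing the pair
$(T,P)$ so that it yields a generalized Fermat equation whose solutions
are known. Panraksa \cite{Pan} used such equations for cycles of length
two.

\section{Heights of preperiodic points}\label{sec:heights}

Throughout, $d\ge4$, $m:=d-1$, and $\ell$ is a prime factor of $m$. We put
\[
f:=f_{d,c},\qquad \cP:=\Per_K(f),\qquad \cT:=\PrePer_K(f),\qquad
D:=[K:\Q].
\]
The set $\cT$ is finite by Northcott's theorem, and we assume that it is
nonempty. The map $f$ permutes $\cP$. Implied constants are effective, and
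are absolute unless a subscript says otherwise.

For a place $v$, let $|\cdot|_v$ extend the usual absolute value of $\Q$,
and let $n_v:=[K_v:\Q_v]/D$. Let $\varepsilon_v$ be $2$ if $v$ is
archimedean and $1$ otherwise. With $h$ the absolute logarithmic height,
set
\[
R_v:=\max(1,|c|_v)^{1/d},\qquad H:=\sum_vn_v\log R_v=h(c)/d.
\]
Call $v$ \emph{large} if it is finite with $R_v>1$, or archimedean with
$R_v\ge4$. The following estimates are standard. If
$|z|_v>\varepsilon_vR_v$, then $|f(z)|_v>|z|_v$, so $z$ has infinite
orbit. Together with $T^d=f(T)-c$, this shows that every $T\in\cT$
satisfies
\begin{equation}\label{eq:shell}
|T|_v\le\varepsilon_vR_v\ \text{ for all }v,\qquad
|T|_v\ge R_v/\varepsilon_v\ \text{ for large }v.
\end{equation}

\begin{lemma}\label{lem:ratio}
Let $T,P\in\cT$ satisfy $T^d\ne P^d$. Then for every $v$,
\begin{equation}\label{eq:close}
|T^d-P^d|_v\le\varepsilon_v^{2d}R_v^{-m}\max(|T|_v,|P|_v)^d,
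\end{equation}
and
\begin{equation}\label{eq:height}
\tfrac mdH-\log4\le h([T:P])\le H+\log2.
\end{equation}
If $H\ge4$, then $TP\ne0$, and such a pair with $P\in\cP$ is determined by
$T/P$.
\end{lemma}

\begin{proof}
At a large place, \eqref{eq:close} follows from \eqref{eq:shell} and
$|T^d-P^d|_v=|f(T)-f(P)|_v\le\varepsilon_v^2R_v$. At any other place it
follows from the triangle inequality. The product formula now gives the
lower bound in \eqref{eq:height}, and \eqref{eq:shell} gives the upper
bound.

Let $H\ge4$. The lower bound is positive, so $TP\ne0$. Suppose that two
such pairs satisfy $T/P=T'/P'$, with $P\ne P'$ periodic. Then
$P^d\ne P'^d$, and
\[
(P/P')^d=\frac{f(T)-f(P)}{f(T')-f(P')}.
\]
The left side has height at least $mH-d\log4$ by \eqref{eq:height}. The
right side has height at most $H+\log4$ by \eqref{eq:shell}. Hence
$H\le\frac{d+1}{d-2}\log4<4$, a contradiction.
\end{proof}

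The next lemma disposes of parameters of small height.

\begin{lemma}\label{lem:small}
\begin{enumerate}[(a)]
\item We have $\log\#\cT\ll D(1+H)$.
\item If $H\ge3$ and $\#\cT>d^k$ for an integer $k\ge1$, then
$H\ge kd/(8D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At each archimedean $v$, cut the disc of radius $2R_v$ into
$O(e^{2H})$ pieces of diameter less than $R_ve^{-H}$. By the product
formula, two points of $\cT$ that lie in the same piece at every such $v$
are equal.

(b) The archimedean places that are not large contribute at most $\log4$
to $H$. The finite places with $R_v^m\le|d|_v^{-2}$ contribute at most
$2(\log d)/m<1$. Hence there is a large $v$ that is archimedean or
satisfies $R_v^m>|d|_v^{-2}$. For $T\in\cT$ we have
\[
\sum_{f^k(\alpha)=0}\frac1{T-\alpha}=\frac{(f^k)'(T)}{f^k(T)}
=\frac{d^k\prod_{0\le j<k}f^j(T)^m}{f^k(T)},
\]
where the sum has $d^k$ terms. By \eqref{eq:shell}, some root $\alpha$
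satisfies $|T-\alpha|_v\le\varepsilon_vR_v^{1-km/2}$. Two distinct points
of $\cT$ share such a root, and the product formula for their difference
gives
\[
\tfrac12km\,n_v\log R_v\le H+\log4\le2H.
\]
Finally $n_v\log R_v\ge(\log2)/D$, since $R_v=|T|_v>1$ when $v$ is finite.
The claim follows because $m\ge3d/4$.
\end{proof}

\section{Kummer theory of preperiodic points}\label{sec:kummer}

Put $G(X,Y):=(X^d-Y^d)/(X-Y)$, so that
\begin{equation}\label{eq:G}
f(T)-f(P)=(T-P)\,G(T,P).
\end{equation}
In this section we show that $G(T,P)$ has the same class in
$K^\times/K^{\times\ell}$ for many of the following pairs.

Fix a multiple $j_0\ge1$ of all the periods with $f^{j_0}(\cT)=\cP$, and
write $T^*:=f^{j_0}(T)$.

\begin{definition}
If $\#\cP\ge2$, let $\Omega$ be the set of $(T,P)\in\cT\times\cP$ such
that $P\ne T^*$ and either $T\in\cP$ or $f(T)\notin\cP$. If $\#\cP=1$, let
$\Omega$ be the set of $(T,P)\in\cT\times\cP$ with $f(T)\notin\cP$. For
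$a\in K^\times$, put
\[
\Omega_a:=\{(T,P)\in\Omega\mid G(T,P)\in aK^{\times\ell}\}.
\]
\end{definition}

Every pair in $\Omega$ has $T^d\ne P^d$. For a finite place $v$, let
$\ord_v$ be the valuation normalized on $K$, and put $e_v:=\ord_v(d)$. We
shall use that $1-\zeta$ divides $d$ for $\zeta\in\mu_d\setminus\{1\}$.

\subsection{Integral parameters}

In the next lemma, the case of periodic $T$ is due to Benedetto
\cite{Ben01}. The argument for nonperiodic $T$ with $\#\cP\ge2$ is a form
of Troncoso's observation on tail points \cite{Tro}.

\begin{lemma}\label{lem:good}
Let $(T,P)\in\Omega$ and suppose that $\ord_v(c)\ge0$. Then
$\ord_vG(T,P)$ is congruent modulo $m$ to an integer in $[0,e_v]$. If
$\#\cP\ge2$, then $\ord_vG(T,P)=0$.
\end{lemma}

\begin{proof}
All points of $\cT$ are $v$-integral. If $T\in\cP$, then \eqref{eq:G}
gives
\begin{equation}\label{eq:product}
\prod_{0\le j<j_0}G\bigl(f^j(T),f^j(P)\bigr)=1,
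\end{equation}
so each factor is a unit.

Suppose that $f(T)\notin\cP$ and $\#\cP\ge2$. The polynomial
$F(z):=(f^{j_0}(z)-T^*)/(z-T^*)$ has $v$-integral coefficients, and
$F(P)=1$. For $\zeta\in\mu_d$ we have $\zeta T\ne T^*$, and so
$F(\zeta T)=0$. Hence every $P-\zeta T$ is a unit above $v$, and so is
$G(T,P)$.

Suppose finally that $\cP=\{P\}$. Then $f^i(T)=\zeta P\ne P$ for some
$i\ge1$ and $\zeta\in\mu_d$. If $\ord_vT\ne\ord_vP$, then
$\ord_vG(T,P)=m\min(\ord_vT,\ord_vP)$. Otherwise
$\ord_v(T-P)\ge\ord_vP$. Since $f(T)-P$ divides $f^i(T)-P=(\zeta-1)P$,
equation \eqref{eq:G} then gives $0\le\ord_vG(T,P)\le e_v$.
\end{proof}

\subsection{Nonintegral parameters}

Suppose that $\ord_v(c)<0$. By \eqref{eq:shell}, all points of $\cT$ have
the same valuation $-t<0$. For $(T,P)\in\Omega$ and $j\ge0$, put
\[
\delta_j:=\ord_v\bigl(f^j(T)/f^j(P)-1\bigr)\in[0,\infty].
\]
Define the \emph{return time} $\tau_v(T,P)$ to be $0$ if $\delta_0>e_v$,
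and otherwise to be the least $j\ge1$ with $\delta_j\le e_v$.

Such a $j$ exists by periodicity if $T\in\cP$. If $T\notin\cP$, let
$i\ge1$ be the last index with $f^i(T)\notin\cP$. Then
$f^i(T)=\zeta f^{i+j_0}(T)$ with $\zeta\in\mu_d\setminus\{1\}$, while
$f^i(P)=f^{i+j_0}(P)$. Hence
$\min(\delta_i,\delta_{i+j_0})\le\ord_v(1-\zeta)\le e_v$.

When $\ord_v(c)\ge0$ we set $\tau_v(T,P):=1$. For periodic $T$ and
$v\nmid d$, the following congruence is contained in
\cite[Section~2]{Zha}.

\begin{lemma}\label{lem:val}
For every $(T,P)\in\Omega$ and every finite $v$, there is an integer
$\gamma$ with $|\gamma|\le e_v$ such that
\[
\ord_vG(T,P)\equiv\bigl(1-\tau_v(T,P)\bigr)e_v+\gamma\pmod m.
\]
In particular, $m\mid\ord_vG(T,P)$ if $v\nmid d$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:good} we may assume that $\ord_v(c)<0$. We have
$G(x,1)\equiv d\pmod{x-1}$. So whenever $e_v<\delta_j<\infty$, equation
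\eqref{eq:G} gives
\[
\delta_{j+1}-\delta_j=\ord_vG\bigl(f^j(T),f^j(P)\bigr)=e_v-mt.
\]
Both $\delta_0$ and $\delta_1$ are finite. If $\tau:=\tau_v(T,P)$ is zero,
we may therefore take $\gamma=0$. Otherwise, applying the formula for
$1\le j<\tau$ gives
\[
\ord_vG(T,P)=\delta_1-\delta_0
\equiv(\delta_\tau-\delta_0)-(\tau-1)e_v\pmod m,
\]
and $\delta_0,\delta_\tau\in[0,e_v]$.
\end{proof}

\subsection{Kummer classes}

Let $S$ be the set of finite places dividing $d$, and let
$w:=\#\mu_d(K)$. Allowing all valuations modulo $\ell$ at $S$ would cost a
factor $\ell^{\#S}$, which is not polynomial in $d$. We avoid this by
moving each pair along its orbit until its return times are small. The
cost is then
\[
E:=(32w^4)^{\#S}\prod_{v\in S}(2e_v+1).
\]

\begin{lemma}\label{lem:E}
We have $\log E\ll D\log d$ and $E\ll_{K,\epsilon}d^\epsilon$.
\end{lemma}

\begin{proof}
First, $\#S\le\sum_{v\in S}e_v\le D\log_2d$. Let $v\mid p$ have
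ramification index $e'$ and residue degree $f'$. Then $K_v$ has
$(p^{f'}-1)p^b$ roots of unity, with $b\le\varphi(p^b)\le e'$. Thus
$w\le p^{2e'f'}$, and multiplying over $S$ gives $w^{\#S}\le d^{2D}$. This
proves the first estimate. For fixed $K$, the number $E$ is at most a
fixed power of the number of divisors of $d$, which proves the second.
\end{proof}

\begin{proposition}\label{prop:twist}
There is an $a\in K^\times$ with $\ell\mid\ord_v(a)$ for all finite
$v\nmid d$ such that
\[
\#\cP\cdot\#\cT\le E\cdot\#(\cO_K^\times/\cO_K^{\times\ell})
\cdot\#\Cl(K)[\ell]\cdot(1+\#\Omega_a).
\]
\end{proposition}

\begin{proof}
Put $L:=2\#S$ and $\cT':=\{T\in\cT\mid f^L(T)\notin\cP\}$. Since $f$ is at
most $w$-to-one on $K$, we have $\#\cT\le w^L\#\cP+\#\cT'$. Let $\Omega'$
consist of the pairs in $\Omega$ with $T\in\cP\cup\cT'$. Its size is
$(\#\cP-1)(\#\cP+\#\cT')$ if $\#\cP\ge2$, and $\#\cT'$ if $\#\cP=1$. In
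both cases,
\[
\#\cP\cdot\#\cT\le2w^L(1+\#\Omega').
\]

Let $(T,P)\in\Omega'$. For $0\le j<L$ the pair $(f^j(T),f^j(P))$ lies in
$\Omega$; write $\tau_v(j)$ for its return time. For each $v\in S$,
discard the last index $j<L$ with $\tau_v(j)>0$, if there is one. At least
$\#S$ indices remain. For fixed $v$, the intervals $[j,j+\tau_v(j))$
attached to the remaining indices are disjoint and lie in $[0,L)$. Hence
some remaining $j$ has $\sum_{v\in S}\tau_v(j)\le L$.

Let $\Omega''$ be the set of pairs in $\Omega$ with
$\sum_{v\in S}\tau_v\le L$. The map $f\times f$ is at most $w$-to-one on
$\cT\times\cP$, so we have shown that $\#\Omega'\le Lw^L\#\Omega''$.

On $\Omega''$ the vector $(\tau_v)_{v\in S}$ takes at most
$\binom{3\#S}{\#S}\le8^{\#S}$ values. By Lemma~\ref{lem:val}, the divisor
of $G(T,P)$ modulo $\ell$ takes at most $8^{\#S}\prod_{v\in S}(2e_v+1)$
values there, all supported on $S$. Each value comes from at most
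$\#(\cO_K^\times/\cO_K^{\times\ell})\cdot\#\Cl(K)[\ell]$ classes of
$K^\times/K^{\times\ell}$. Let $a$ represent the most frequent class, with
$a=1$ if $\Omega''$ is empty. The result follows because $2L\le4^{\#S}$.
\end{proof}

\section{A gap principle for a cyclic cover}\label{sec:gap}

Let $C/\overline\Q$ be the smooth projective model of $Y^\ell=G(X,1)$, and
let $J$ be its Jacobian. The map $X$ is a $\mu_\ell$-cover of the line. It
is totally ramified over $B:=\mu_d\setminus\{1\}$ and, since $\ell\mid m$,
unramified elsewhere. The genus of $C$ is $(\ell-1)(m-2)/2\ge1$.

For $\xi\in C(\overline\Q)$, let $[\xi]$ be the class of
$\xi-\ell^{-1}X^*(\infty)$ in $J(\overline\Q)\otimes\R$. Then
$\sum_{\sigma\in\mu_\ell}[\sigma\xi]=0$, and $[b]=0$ for every
ramification point $b$. We give this space the N\'eron--Tate inner product,
normalized as in \eqref{eq:neron} below.

\begin{proposition}\label{prop:gap}
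Let $\xi,\xi'\in C(\overline\Q)$ lie over distinct points
$x,x'\notin\mu_d\cup\{\infty\}$. Then
\begin{gather*}
\|[\xi]\|^2\ge\frac{(\ell-1)(m-2)}{\ell}\,h(x)-O(d),\\
-\bigl(h(x)+h(x')+O(d)\bigr)\le\langle[\xi],[\xi']\rangle
\le\frac{h(x)+h(x')+O(d)}{\ell}.
\end{gather*}
\end{proposition}

The main terms are those of Mumford \cite{Mum}. What we need is the
dependence of the errors on $d$ and $\ell$, which we obtain one place at a
time.

\subsection{Local pairings}

Work over a number field containing the coordinates of all points involved.
Let $(\cdot,\cdot)_v$ be N\'eron's symmetric local pairing of degree-zero
divisors with disjoint supports \cite{Gro}. We choose the sign so that
$(\operatorname{div}\phi,A)_v=-\log|\phi(A)|_v$. Then
\begin{equation}\label{eq:neron}
\sum_vn_v(A,A')_v=-\langle A,A'\rangle.
\end{equation}
Put
\[
\lambda_v(x,x'):=\log^+|x|_v+\log^+|x'|_v-\log|x-x'|_v,
\]
so that $\sum_vn_v\lambda_v(x,x')=h(x)+h(x')$. Fix ramification points
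$b_1\ne b_2$ over $\zeta_1,\zeta_2\in B$. For distinct points $\xi,\xi'$
over $x,x'\notin\mu_d\cup\{\infty\}$, where now $x=x'$ is allowed, define
\[
g_v(\xi,\xi'):=(\xi-b_1,\xi'-b_2)_v
+\frac{\lambda_v(x,\zeta_2)+\lambda_v(\zeta_1,x')
-\lambda_v(\zeta_1,\zeta_2)}{\ell}.
\]
By \eqref{eq:neron},
\begin{equation}\label{eq:global}
\langle[\xi],[\xi']\rangle=\frac{h(x)+h(x')}{\ell}
-\sum_vn_vg_v(\xi,\xi').
\end{equation}
Since $\sum_\sigma(\sigma\xi'-b_2)$ is the divisor of
$(X-x')/(X-\zeta_2)$, we also have
\begin{equation}\label{eq:trace}
\sum_{\sigma\in\mu_\ell}g_v(\xi,\sigma\xi')=\lambda_v(x,x')
\qquad(x\ne x').
\end{equation}

\begin{lemma}\label{lem:green}
Let $\theta_v:=-\log|d|_v$ if $v$ is finite, and $\theta_v:=d$ otherwise.
Then
\begin{align}
g_v(\xi,\xi')&\ge-O(\theta_v)/\ell,\label{eq:g1}\\
\sum_{\sigma\ne1}g_v(\xi,\sigma\xi)&\ge
\frac{\ell-1}{\ell}\sum_{\zeta\in B}\lambda_v(x,\zeta)-O(\theta_v).
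\label{eq:g2}
\end{align}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:gap}, given
Lemma~\ref{lem:green}]
We have $\sum_vn_v\theta_v=d+\log d$. The upper bound for the inner
product follows from \eqref{eq:global} and \eqref{eq:g1}. Applying it to
each term of $[\xi']=-\sum_{\sigma\ne1}[\sigma\xi']$ gives the lower
bound. Finally, \eqref{eq:global} and \eqref{eq:g2} give
\[
\|[\xi]\|^2=-\sum_{\sigma\ne1}\langle[\xi],[\sigma\xi]\rangle
\ge\frac{\ell-1}{\ell}\bigl(mh(x)-2h(x)\bigr)-O(d).\qedhere
\]
\end{proof}

To prove the lemma, fix $\xi$ and $v$, and write $g:=g_v(\xi,\cdot)$ and
$\lambda:=\lambda_v$.

\subsection{Finite places}

We use potential theory on the Berkovich analytification of $C$ over
$\CC_v$; see \cite{Thu}. The function $(\xi-b_1,\cdot-b_2)_v$ extends to
it with Laplacian $\delta_{b_1}-\delta_\xi$. Hence
$dd^cg=\ell^{-1}X^*\delta_{\eta_0}-\delta_\xi$, where $\eta_0$ is the
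Gauss point.

Let $\zeta\in B$, and let $t\ge\theta_v$ with $e^{-t}\in|\CC_v^\times|$.
Let $\eta$ be the point given by the disc of radius $e^{-t}$ about
$\zeta$. Distinct $d$-th roots of unity are at distance at least $|d|_v$,
so the reduction of a suitable constant multiple of $G(X,1)$ at $\eta$ has
a simple zero. Thus $G(X,1)$ is not an $\ell$-th power in the completed
residue field of $\eta$, and $\eta$ has a single preimage $\tilde\eta$.

The function $\psi:=\min(\lambda(\cdot,\zeta),t)\ge0$ has Laplacian
$\delta_{\eta_0}-\delta_\eta$. Therefore $g-\ell^{-1}\psi\circ X$ has
Laplacian $\delta_{\tilde\eta}-\delta_\xi$, and attains its minimum at
$\tilde\eta$. Extending \eqref{eq:trace} by continuity gives
$\ell g(\tilde\eta)=\psi(x)$. Consequently,
\begin{equation}\label{eq:finite}
\ell g(\xi')\ge\psi(x)+\psi(x')-t.
\end{equation}
The choice $t=\theta_v$ proves \eqref{eq:g1}.

For \eqref{eq:g2}, choose $\zeta\in B$ nearest to $x$, and take
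$t=\max(\theta_v,\lambda(x,\zeta))$. Then \eqref{eq:finite} gives
$\ell g(\sigma\xi)\ge\lambda(x,\zeta)-\theta_v$. By the ultrametric
inequality, the other points $\zeta'\in B$ contribute
\[
\sum_{\zeta'\ne\zeta}\lambda(x,\zeta')
\le\sum_{\zeta'\ne\zeta}\lambda(\zeta,\zeta')\le\theta_v.
\]
This proves Lemma~\ref{lem:green} for finite $v$.

\subsection{Archimedean places}

Now $g$ extends continuously to a map $C(\CC)\to(-\infty,\infty]$, since
the two singularities at $b_1$ cancel. It has a logarithmic pole of weight
one at $\xi$ and is harmonic near $X^{-1}(\infty)$. The function
$g-\ell^{-1}\log^+|X|$ is harmonic away from $\xi$ and $X^{-1}(\infty)$.
Put
\[
M:=-\min g,\qquad u:=g+M\ge0.
\]
The first three steps prove $M\ll d/\ell$, which is \eqref{eq:g1}.

\emph{Step 1: boundary means.}
The preimages of $|X|<1$ and of $1<|X|\le\infty$ are disjoint unions of
discs $U_1,\dots,U_\ell$ and $V_1,\dots,V_\ell$, and $u$ is superharmonic
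on each. In particular, $u$ vanishes at a point over some $x_0$ with
$|x_0|=1$. Let $\alpha_j$ and $\beta_k$ be the means of $u$ over
$\partial U_j$ and $\partial V_k$. The Poisson formula gives
\begin{equation}\label{eq:poisson}
u\ge\frac{1-|X|}{1+|X|}\,\alpha_j\ \text{ on }U_j,\qquad
u\ge\frac{|X|-1}{|X|+1}\,\beta_k\ \text{ on }V_k.
\end{equation}
By \eqref{eq:trace} and Jensen's formula, $\sum_k\beta_k=\ell M$.

\emph{Step 2: some $\alpha_j$ is small.}
Let $\underline u(y)$ be the minimum of $u$ on the fiber over $y$. The
function $\underline u(y)-\ell^{-1}\log^+|y|$ is superharmonic on $\CC$.
Indeed, away from $B$ it is locally a minimum of superharmonic functions,
and it is continuous at $B$. It vanishes at $x_0$, so the mean of
$\underline u$ over $|y-x_0|\le2$ is at most $(\log3)/\ell$. The disc
$|y|\le1/2$ makes up $1/16$ of this area. Hence $u\ll1/\ell$ at some point
with $|X|\le1/2$, and \eqref{eq:poisson} gives an index $j$ with
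$\alpha_j\ll1/\ell$.

\emph{Step 3: crossing the unit circle.}
The ramification points cut $\partial U_j$ into $m$ arcs, each of angle at
least $2\pi/d$ and each bordering one $V_k$. The monodromy about every
point of $B$ is the same generator of $\mu_\ell$. The discs $V_k$
therefore occur cyclically, and each borders exactly $m/\ell$ arcs.

Take an arc bordering $V_k$, and let $\xi_1$, over $x_1$, lie in its
central subarc of angle $2\pi/(3d)$. The disc $|y-x_1|\le1/d$ avoids $B$,
so it lifts to a disc about $\xi_1$ whose part with $|X|>1$ lies in $V_k$.
On at least $1/16$ of this disc we have $|X|\ge1+1/(2d)$. The mean value
inequality for $u-\ell^{-1}\log^+|X|$ and \eqref{eq:poisson} give
\[
u(\xi_1)\ge\frac{\beta_k}{16(4d+1)}-\frac1{d\ell}.
\]
Integrating over the $m$ central subarcs, and using $u\ge0$ elsewhere, we
obtain
\[
\alpha_j\ge\frac{m}{3d\ell}\sum_k\frac{\beta_k}{16(4d+1)}-\frac1{d\ell}
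=\frac{mM}{48d(4d+1)}-\frac1{d\ell}.
\]
With Step 2, this proves $M\ll d/\ell$.

\emph{Step 4: near a branch point.}
Let $\zeta\in B$ be nearest to $x$. For any other $\zeta'\in B$ we have
$|x-\zeta'|\ge|\zeta-\zeta'|/2$, and hence
$\lambda(x,\zeta')\le\lambda(\zeta,\zeta')+O(1)$. The product of the
numbers $|\zeta-\zeta'|$ is $d/|\zeta-1|\ge1$. So these $\zeta'$
contribute at most $O(d)$ to the right side of \eqref{eq:g2}. If
$|x-\zeta|\ge1/d$, then $\lambda(x,\zeta)\le\log(2d)$, and \eqref{eq:g2}
follows from \eqref{eq:g1}.

Suppose that $|x-\zeta|<1/d$. The preimage of $|X-\zeta|\le1/d$ is the
unit disc in a coordinate $q$ with $q^\ell=d(X-\zeta)$. Put $q_0:=q(\xi)$.
The minimum principle for $g-\ell^{-1}\log^+|X|$ shows that on this disc
\[
g\ge\log\left|\frac{1-\overline{q_0}\,q}{q-q_0}\right|-M-\frac1{d\ell}.
\]
We have $\prod_{\sigma\ne1}|1-\sigma|=\ell$ and
$\prod_{\sigma\ne1}\bigl|1-\sigma|q_0|^2\bigr|\ge1$. Summing over
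$q=\sigma q_0$ therefore gives
\[
\sum_{\sigma\ne1}g(\sigma\xi)\ge
\frac{\ell-1}{\ell}\log\frac1{d|x-\zeta|}-\log\ell-\ell M-1.
\]
This proves \eqref{eq:g2} and completes the proof of
Lemma~\ref{lem:green}.\qed

\section{Polynomial bounds for preperiodic points}\label{sec:proof}

Fix $a$ as in Proposition~\ref{prop:twist}. Let $J_a/K$ be the Jacobian of
the twist $C_a\colon aY^\ell=G(X,1)$, and put
\[
\Lambda:=D\log d+\log|\Delta_K|.
\]
Suppose that $H\ge4$. For $(T,P)\in\Omega_a$ we have
$G(T/P,1)=G(T,P)/P^m\in aK^{\times\ell}$, so we may choose a point of
$C_a(K)$ over $T/P$. Identify $C_a$ with $C$ over $\overline\Q$ by scaling
$Y$. By Lemma~\ref{lem:ratio}, we obtain a set
$\Xi\subset C(\overline\Q)$ of $\#\Omega_a$ points with distinct
$X$-coordinates, none in $\mu_d\cup\{\infty\}$. The vectors $[\xi]$ for
$\xi\in\Xi$ lie in $J_a(K)\otimes\R$.

\subsection{Descent}

\begin{lemma}\label{lem:rank}
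We have $\rank J_a(K)\le r$ for a positive integer $r\ll d\ell\Lambda$.
\end{lemma}

\begin{proof}
Let $K':=K(\mu_\ell)$. A generator $\sigma$ of the deck group makes
$J_a(K')$ a $\Z[\mu_\ell]$-module, say of rank $\rho$. The group
$\operatorname{Gal}(K'/K)$ acts semilinearly on $J_a(K')\otimes\Q$ and
faithfully on $\Q(\mu_\ell)$. By Galois descent,
\[
\rank J_a(K)=\rho(\ell-1)/[K':K].
\]
It remains to prove $\rho\ll m[K':K]\Lambda$.

Let $\Sigma$ consist of the archimedean places and those dividing $d\ell$.
For a finite extension $F/K'$, let $h^i(F,\cdot)$ denote the
$\F_\ell$-dimension of the $i$-th cohomology of the Galois group of the
maximal extension of $F$ unramified outside $\Sigma$. The curve $C_a$ has
good reduction outside $\Sigma$. The Kummer sequence of the isogeny
$1-\sigma$ thus gives $\rho\le h^1(K',J_a[1-\sigma])$.

Let $N\subset\F_\ell^B$ be the sum-zero submodule of the permutation
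module on $B$. By Poonen--Schaefer \cite[Section~6]{PS}, the module
$J_a[1-\sigma]$ is the quotient of $N$ by the constant vectors. The long
exact sequences and Shapiro's lemma give
\[
\rho\le1+h^2(K',\F_\ell)+\sum_Fh^1(F,\F_\ell).
\]
Here $F=K'(\zeta)$, with one $\zeta$ from each Galois orbit in $B$, so
that $\sum_F[F:K']=m$.

For each of these fields, and for $F=K'$, Kummer theory and class field
theory \cite[Section~8.3]{NSW} give
\[
h^i(F,\F_\ell)\le\#\Sigma_F+\dim\Cl(F)[\ell]\qquad(i=1,2),
\]
where $\Sigma_F$ is the set of places of $F$ over $\Sigma$. Clearly
$\#\Sigma_F\ll[F:\Q]\log d$. Every ideal class contains an integral ideal
of norm at most $|\Delta_F|^{1/2}$, so
$\#\Cl(F)\le|\Delta_F|\zeta_F(2)\le2^{[F:\Q]}|\Delta_F|$. Finally
$F\subseteq K(\mu_{d\ell})$, so the root discriminant of $F$ is at most
$d\ell$ times that of $K$. Hence $h^i(F,\F_\ell)\ll[F:K]\Lambda$, and the
bound for $\rho$ follows.
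\end{proof}

\subsection{Large degrees}

We count almost orthogonal vectors by a standard combination of a trace
inequality with tensor powers; compare Alon \cite[Section~9]{Alo}.

\begin{lemma}\label{lem:packing}
Suppose that $n$ unit vectors in $\R^r$ have pairwise inner products in
$[-\beta,\alpha]$, where $0\le\alpha\le\beta\le1$. Let $k\ge1$ be odd, and
put $r_k:=\binom{r+k-1}{k}$. If $r_k(\alpha\beta)^k\le1/2$, then
$n\le4r_k$.
\end{lemma}

\begin{proof}
The matrix $(t_{ij})$ of $k$-th powers of the inner products is positive
semidefinite, with trace $n$ and rank at most $r_k$. Thus
$\sum t_{ij}\ge0$ and $\sum t_{ij}^2\ge n^2/r_k$. It follows that
\[
\frac{n^2}{r_k}-n^2(\alpha\beta)^k
\le\sum_{i,j}(t_{ij}-\alpha^k)(t_{ij}+\beta^k)\le2n,
\]
since the terms with $i\ne j$ are nonpositive.
\end{proof}

Suppose that $H$ exceeds a suitable absolute constant. By
\eqref{eq:height} and Proposition~\ref{prop:gap}, we have
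$\|[\xi]\|^2\gg dH$ for $\xi\in\Xi$. The same results show that distinct
$\xi,\xi'\in\Xi$ satisfy
\begin{equation}\label{eq:angles}
-\beta\le\frac{\langle[\xi],[\xi']\rangle}{\|[\xi]\|\,\|[\xi']\|}
\le\frac\beta\ell,\qquad\text{where }0<\beta\ll\frac1d+\frac1H.
\end{equation}

\subsection{Bounded degrees}

For small $d$ the estimate \eqref{eq:angles} may be vacuous. The following
argument replaces it, and it also applies when $C$ has genus one.

\begin{lemma}\label{lem:bounded}
There is an effective constant $H_d\ge4$, depending only on $d$, such that
$\log(1+\#\Omega_a)\ll_dr$ whenever $H\ge H_d$.
\end{lemma}

\begin{proof}
Let $Z:=X^{-1}(\mu_d)$, and let $W\subset J$ be the set of differences of
points of $Z$. Both are finite, and we give them the reduced structure. We
use the local heights $\lambda_{Z,v}$ and $\lambda_{W,v}$ of closed
subschemes and their functorial properties \cite{Sil}. The terms $O_v(1)$
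below have weighted sum $O_d(1)$. They are effective, since $C$, $J$, $Z$
and $W$ are explicitly determined by $d$ and $\ell$.

For $\xi\in\Xi$ over $x$, inequality \eqref{eq:close} says that
\[
\sum_{\zeta\in\mu_d}\lambda_v(x,\zeta)\ge m\log R_v-2d\log\varepsilon_v.
\]
The divisor $\ell Z-X^*(\mu_d)$ is effective and $m\ge\ell$, so
$\lambda_{Z,v}(\xi)\ge\log R_v-O_v(1)$. The difference map
$C\times C\to J$ sends $Z\times Z$ into $W$. Hence, for $\xi,\xi'\in\Xi$
with $\xi-\xi'\notin W$,
\[
\lambda_{W,v}(\xi-\xi')
\ge\min\bigl(\lambda_{Z,v}(\xi),\lambda_{Z,v}(\xi')\bigr)-O_v(1)
\ge\log R_v-O_v(1).
\]
Outside $W$, the height attached to $W$ is at most a constant multiple of
an ample height, up to a bounded term. Summing over $v$ therefore gives
$\|[\xi]-[\xi']\|^2\gg_dH$ once $H_d$ is large enough.

On the other hand, $\|[\xi]\|^2\ll_d1+h(x)\ll H$. Since $C$ embeds in $J$,
each $\xi$ admits at most $\#W$ points $\xi'$ with $\xi-\xi'\in W$.
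Comparing volumes of balls in $\R^r$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of (a)]
If $H<3$, we apply Lemma~\ref{lem:small}(a). If $3\le H\le d$, then
Lemma~\ref{lem:small}(b) gives $\#\cT\le d^{8D+1}$. So assume that $H>d$.
We have $\#(\cO_K^\times/\cO_K^{\times\ell})\le\ell^D$ and
$\#\Cl(K)\le2^D|\Delta_K|$. By Lemma~\ref{lem:E} and
Proposition~\ref{prop:twist}, it suffices to show that
$\log(1+\#\Omega_a)\ll\Lambda$.

Let $k$ be the least odd integer with $k\ge\Lambda/\log d$. By
Lemma~\ref{lem:rank} and \eqref{eq:angles},
\[
r_k^{1/k}\le e(1+r/k)\ll d\ell\log d,\qquad
r_k^{1/k}\,\frac{\beta^2}{\ell}\ll\frac{\log d}{d}.
\]
Hence there is an absolute constant $d_0$ such that
Lemma~\ref{lem:packing} applies, with $\alpha=\beta/\ell$, whenever
$d\ge d_0$. It gives $\log(1+\#\Omega_a)\ll k\log d\ll\Lambda$.

For each of the finitely many $d<d_0$, we use Lemmas~\ref{lem:rank}
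and~\ref{lem:bounded} if $H\ge H_d$, and Lemma~\ref{lem:small}(a) if
$H<H_d$.
\end{proof}

\begin{proof}[Proof of (b)]
By (a), we may assume that $d$ is large in terms of $K$. We may also
assume that $\#\cT>d$, because $s\ge1$. Lemma~\ref{lem:small}(a) then
gives $H\ge3$, and Lemma~\ref{lem:small}(b) gives $H\ge d/(8D)$. Thus
\eqref{eq:angles} holds with $\beta\ll_K1/d$, and
$r\beta^2/\ell\ll_K(\log d)/d$. Lemma~\ref{lem:packing} with $k=1$ yields
\[
\#\Omega_a\le4r\ll_Kd\ell\log d.
\]
The unit group has rank $s-1$. So Proposition~\ref{prop:twist} and
Lemma~\ref{lem:E} give
\[
\#\cP\cdot\#\cT\ll_{K,\epsilon}d^{1+\epsilon}\ell^{\,s}
\le d^{\,s+1+\epsilon}.\qedhere
\]
\end{proof}

\section{Optimal bounds over \texorpdfstring{$\Q$}{Q}}\label{sec:Q}

Let $K=\Q$ and let $d$ be even, so that $m$ is odd.

\subsection{Diophantine input}

We use the following known results. In (F1)--(F4), the integers
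$U,V,W$ are nonzero and pairwise coprime.
\begin{enumerate}[(F1)]
\item For odd $n\ge3$, the equation $U^n-V^{2n}=W^2$ has no solution. For
$n\ge5$ this is due to Darmon--Merel \cite{DM} and Poonen \cite{Poo}. For
$n=3$ it follows from the classical fact that $(1,0)$ is the only affine
rational point of $y^2=x^3-1$.
\item For $n\ge5$, the equation $U^n+V^n=3W^2$ has no solution
(Bennett--Skinner \cite[Theorem~1.1]{BS}).
\item For a prime $q\ge3$, the equation $U^q+V^q=2W^3$ forces $|UV|=1$.
This is classical for $q=3$, and is part of Bennett--Vatsal--Yazdani
\cite[Theorem~1.5]{BVY} for $q\ge5$.
\item For $n\ge4$, the equation $U^4+V^2=W^n$ has no solution
(Bennett--Ellenberg--Ng \cite{BEN}).
\item For a prime $\ell\ge5$, there are no nonzero coprime integers with
$U+V+W=0$ and $32\mid V$ such that $\ell\mid\ord_p(UVW)$ for every prime
$p\ge5$.
\end{enumerate}
Statement (F5) is the usual Frey curve argument \cite[Section~4]{Ser}.
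After exchanging $U$ and $W$ we may assume that $U\equiv-1\pmod4$. The
curve $y^2=x(x-U)(x+V)$ is then semistable, with minimal discriminant
$2^{-8}(UVW)^2$ and irreducible $\ell$-torsion. It is modular \cite{Wil},
and level lowering \cite{Rib} produces a nonzero cusp form of weight two
on $\Gamma_0(6)$. There is no such form.

\subsection{Periodic points}

For $(T,P)\in\Omega$, write $[T:P]=[x:y]$ with coprime integers $x,y$.
Then $x\ne\pm y$. The homogeneous cyclotomic values $\Phi_k(x,y)$ with
$k\mid d$ are pairwise coprime away from $d$. So Lemma~\ref{lem:val} gives
\begin{equation}\label{eq:cyclotomic}
m\mid\ord_p\Phi_k(x,y)\qquad(k\mid d,\ k>1,\ p\nmid d).
\end{equation}

By \eqref{eq:shell}, all points of $\cT$ have the same denominator $N$. If
$x/N$ and $y/N$ are distinct periodic points, Lemma~\ref{lem:good} shows
that every prime factor of $G(x,y)$ divides $N$. In particular, $x$ and
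$y$ are coprime. If $N$ is odd, then the factor $x+y$ of $G(x,y)$ is odd
for every such pair, and so $\#\cP\le2$. For parts (d) and (a) we may
therefore assume that $N$ is even.

\begin{proof}[Proof of Theorem~\ref{thm:Q}(d)]
For each odd prime $p\mid\gcd(d,N)$, choose a function
$\chi_p\colon\F_p^\times\to\{\pm1\}$ with $\chi_p(-t)=-\chi_p(t)$. Let
$2k\mid d$. Suppose that two distinct periodic points $x/N$ and $y/N$
satisfy $x\equiv y\pmod4$, and $\chi_p(x^k)=\chi_p(y^k)$ for all these
$p$. Then $x^k+y^k$, which divides $G(x,y)$, is $2$ modulo $4$ and has no
odd prime factor dividing $d$. By \eqref{eq:cyclotomic}, it is twice an
$m$-th power.

If $\#\cP>2\cdot4^{\omega(d)-1}$, the pigeonhole principle gives a pair
satisfying these conditions for any two prescribed values of $k$. There
are three cases.

If $4\mid d$, take $k=1,2$. Then $x+y=2V^m$ and $x^2+y^2=2U^m$, so
\begin{equation}\label{eq:four}
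U^m-V^{2m}=\bigl((x-y)/2\bigr)^2.
\end{equation}
The integers $(x\pm y)/2$ are nonzero and coprime, so this contradicts
(F1).

If $6\mid d$, take $k=1,3$. Then $x+y=2V^m$ with $3\nmid V$, and
$x^2-xy+y^2=U^m$. Hence $U^m+(-V^2)^m=3((x-y)/2)^2$, contrary to (F2).

If $d\equiv10\pmod{12}$, then $3\mid m$ and $d$ has a prime factor
$q\ge5$. Taking $k=q$ gives $x^q+y^q=2W^3$. By (F3) we get $x=\pm y$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Q}(a)]
Part (d) covers the powers of $2$. So let $6\mid d$, which forces
$\ell\ge5$. Suppose that two distinct periodic points $x/N$ and $y/N$ have
$x\equiv-y\pmod4$. In the identity
\[
3(x^2+xy+y^2)-2(x+y)^2-(x^2-xy+y^2)=0,
\]
the middle term is divisible by $32$, and the greatest common divisor of
the terms is a power of $3$. After dividing by it, \eqref{eq:cyclotomic}
contradicts (F5).

Thus the numerators of all periodic points agree modulo $4$. For distinct
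periodic points $T=x/N$ and $P=y/N$, it follows that
$\ord_2G(x,y)=\ord_2d$. Hence
\[
\ord_2G(T,P)=\ord_2d-m\ord_2N<0
\]
for every such pair. This contradicts \eqref{eq:product} unless
$\#\cP\le1$.
\end{proof}

\subsection{Preperiodic points}

Now $N$ may have either parity. If $0\in\cT$, then $c\in\cT$, and
\eqref{eq:shell} shows that $c$ is an integer with $|c|\le2$. The orbit of
$0$ escapes for $c=1,\pm2$. Hence
\begin{equation}\label{eq:zero}
0\in\cT\quad\Longrightarrow\quad c\in\{0,-1\},
\end{equation}
and for these two parameters $\cT=\{0,\pm1\}$.

\begin{proof}[Proof of Theorem~\ref{thm:Q}(b)]
We may assume that $c\ne0,-1$. By (a), it suffices to show that
$f(\cT)=\cP$. If $f(T)\notin\cP$ for some $T\in\cT$, there is a $P$ such
that $(T,P)$ and $(-T,P)$ both lie in $\Omega$. Thus
\eqref{eq:cyclotomic} holds for both $(x,y)$ and $(-x,y)$. If $x$ and $y$
are odd, we choose the sign so that $x\equiv y\pmod4$, and obtain the
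impossible equation \eqref{eq:four}. Otherwise $x+y=U^3$, $x-y=V^3$ and
$x^2+y^2=W^3$, with $U,V,W$ odd and pairwise coprime. Then
$U^6+V^6=2W^3$, and (F3) gives $|x\pm y|=1$. Hence $xy=0$, contrary to
\eqref{eq:zero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Q}(c)]
Suppose that $(T,P)\in\Omega$. Then $xy\ne0$ by \eqref{eq:zero}. Every odd
prime factor of $\Phi_8(x,y)=x^4+y^4$ is $1$ modulo $8$, and so does not
divide $d$. By \eqref{eq:cyclotomic}, $x^4+y^4$ equals $W^m$ or $2W^m$.
The first case contradicts (F4). So does the second, since it gives
\[
(xy)^4+\bigl((x^4-y^4)/2\bigr)^2=W^{2m}.
\]
Hence $\Omega$ is empty. This means that $\cP$ is a single fixed point $P$
and that $\cT=\{\pm P\}$.
\end{proof}

\section{The remaining cases}\label{sec:open}

Three natural statements are not proved here.

The first is uniform boundedness for $d=2$, and for $d=3$ over fields
containing $\sqrt{-3}$. For $d=2$ there is no prime $\ell\mid d-1$, and
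for $d=3$ the curve $C$ has genus zero.

The second is a bound independent of $d$, which follows from the $abc$
conjecture for $d\ge5$ \cite{DH}. Lemma~\ref{lem:packing} already bounds
$\#\Omega_a$ by a constant multiple of the rank bound. An improvement
along these lines would therefore need fewer twists, or a better estimate
than Lemma~\ref{lem:rank}.

The third is a bound depending on $K$ only through $[K:\Q]$. The
discriminant enters our proof only through the $\ell$-torsion of the class
groups in Proposition~\ref{prop:twist} and Lemma~\ref{lem:rank}. For fixed
$d$, the bound is thus uniform over any family of fields of bounded degree
in which these torsion groups have bounded order. We do not know how to
remove that condition.

\end{document}
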